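\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem*{notation}{Notation}

\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\vol}{vol}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\ee}{\mathsf e}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}

\begin{document}

\title{Absolute Lipschitz Extendability Into $L_p$ for $p\le 1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

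\begin{abstract}
We prove that for $0<p\le 1/2$, every Lipschitz map from a subset of an arbitrary metric space into the quasi-Banach space $L_p[0,1]$ extends to the whole space, with a loss of at most $C^{1/p}$ in the Lipschitz constant. This fails for $1/2<p\le 1$. More generally, for every metric space, extendability of Lipschitz maps into $L_p$ is equivalent, up to the endpoint exponent, to extendability of $p$-H\"older maps into Hilbert space. As a consequence, we determine all pairs $0<q\le\infty$, $0<p\le 1$ for which Lipschitz maps from subsets of $L_q$ into $L_p$ extend. We also show that $\ell_p$ satisfies the analogue of Kirszbraun's theorem, but does not admit extensions from arbitrary metric spaces for any $0<p\le1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cN$ be a subset of a metric space $(\cM,\rho)$, and let $Z$ be a quasi-Banach space. The \emph{Lipschitz extension problem} is to extend a Lipschitz map $f:\cN\to Z$ to $\cM$ while controlling its Lipschitz constant.

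One line of work lets $Z$ be arbitrary and bounds the loss by some dimension of $\cN$. For Banach targets, see Johnson, Lindenstrauss and Schechtman \cite{JLS} and Lee and Naor \cite{LN}. For $p$-Banach targets with $0<p<1$, doubling spaces were treated by Albiac, Ansorena, C\'uth and Doucha \cite{AACD}, and spaces of finite Nagata dimension by B\'ima \cite{Bima}; see also \cite{AA}. These estimates deteriorate with the dimension, and they do so faster when $p$ is small.

A second line of work, going back to Kirszbraun \cite{Kir} and Ball \cite{Ball}, fixes a classical target and looks for bounds that do not involve $\cN$ at all. We know of no result of this kind for the spaces $L_p$ or $\ell_p$ with $p<1$. In this paper we prove such results. It turns out that for the target $L_p$, the problem becomes \emph{easier} as $p$ decreases, and that every obstruction disappears at $p=1/2$.

\begin{defn}
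Let $Z$ be a metric space or a quasi-Banach space. We denote by $\ee(\cM,Z)$ the infimum of those $C\in(0,\infty]$ for which every Lipschitz map $f:\cN\to Z$, defined on any non-empty $\cN\subseteq\cM$, has an extension $F:\cM\to Z$ with $\Lip F\le C\Lip f$. The same definition applies when $\cM$ is a quasi-Banach space. We say that $Z$ has the \emph{absolute extension property} if $\ee(\cM,Z)$ is bounded over all metric spaces $\cM$.
\end{defn}

\begin{notation}
Scalars are real, and $L_p=L_p[0,1]$ carries the quasi-norm $\|\cdot\|_p$. For $0<p\le1$, we write $\Lambda_p$ for the same set with the metric $d_p(f,g)=\int|f-g|^p$. For $0<\alpha\le 1$, we put $\cM^\alpha=(\cM,\rho^\alpha)$. Thus
\begin{equation}\label{eq:dictionary}
\ee(\cM,L_p)^p=\ee(\cM^p,\Lambda_p).
\end{equation}
The symbol $\lesssim$ hides a universal constant, in particular one independent of $p$. Any further dependence is shown by a subscript.
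\end{notation}

We will use the following classical results about Hilbert space.

\begin{thm}\label{thm:classical}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item \textup{(Kirszbraun \cite{Kir})} If $\cM$ is a subset of a Hilbert space, then $\ee(\cM,\ell_2)\le1$.
\item \textup{(Minty \cite{Min})} If $0<\alpha\le1/2$, then $\ee(\cM^\alpha,\ell_2)\le1$ for every metric space $\cM$.
\item \textup{(Ball \cite{Ball}; Naor, Peres, Schramm and Sheffield \cite{NPSS})} If $2\le q<\infty$, then $\ee(L_q,\ell_2)<\infty$.
\item \textup{(Schoenberg \cite{Sch})} If $0<q\le2$ and $0<\alpha\le q/2$, then $L_q$ with the metric $\|f-g\|_q^\alpha$ embeds isometrically into $\ell_2$.
\end{enumerate}
\end{thm}

Ball's question of whether $\ee(\ell_2,L_1)$ is finite was recently answered by Naor \cite{Naor26}, who proved that $\ee(\cM,L_1)\lesssim\ee(\cM,\ell_2)^2$. For the target $\ell_1$, see also \cite{OAI}. This is the earlier work closest to ours.

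A Banach space with the absolute extension property has an injective bidual \cite{Lin}. Hence no infinite-dimensional Banach space of finite cotype has this property, and in particular no $L_p$ with $1\le p<\infty$ has it. Our main result shows that the situation is different without local convexity.

\begin{introthm}[cf.\ Theorem \ref{thm:upper} and Section \ref{sec:converse}]\label{A}
Let $0<p\le1$. Then $L_p$ has the absolute extension property if and only if $p\le1/2$. In that case $\ee(\cM,L_p)\le C^{1/p}$ for every metric space $\cM$, where $C$ is a universal constant.
\end{introthm}

No assumption is made on $\cM$ or $\cN$, not even separability, and the extension takes values in the original space $L_p$. In the language of Lipschitz free $p$-spaces, Theorem \ref{A} says that for $p\le 1/2$, every operator $\mathcal F_p(\cN)\to L_p$ extends to $\mathcal F_p(\cM)$.

Theorem \ref{A} is a consequence of a two-sided comparison with Hilbert space that holds for each individual metric space.

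\begin{introthm}[cf.\ Theorems \ref{thm:upper} and \ref{thm:lower}]\label{B}
For every metric space $\cM$, every $0<p\le1$ and every $0<\theta<1$,
\[
\ee(\cM^\theta,\ell_2)^p\lesssim_\theta\ee(\cM,\Lambda_p)\lesssim\ee(\cM,\ell_2)^2.
\]
Consequently, by \eqref{eq:dictionary},
\[
\sup\{p\le1:\ee(\cM,L_p)<\infty\}=\sup\{\alpha\le1:\ee(\cM^\alpha,\ell_2)<\infty\}.
\]
\end{introthm}

For the classical function spaces, the endpoint can be decided as well.

\begin{introthm}[cf.\ Section \ref{sec:converse}]\label{C}
Let $0<p\le1$ and $0<q\le\infty$. Then $\ee(L_q,L_p)<\infty$ if and only if $p\le\alpha(q)$, where
\[
\alpha(q)=\begin{cases}q/2,&0<q\le2,\\ 1,&2\le q<\infty,\\ 1/2,&q=\infty.\end{cases}
\]
\end{introthm}

The absence of atoms is essential in Theorem \ref{A}, but not for Hilbertian domains.

\begin{introthm}[cf.\ Propositions \ref{prop:lp} and \ref{prop:lpneg}]\label{D}
Let $0<p\le1$. Then $\ee(\cM,\ell_p)^p\lesssim\ee(\cM,\ell_2)^2$ for every metric space $\cM$. In particular, $\ee(\ell_2,\ell_p)<\infty$. However, $\ee(\ell_\infty,\ell_p)=\infty$.
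\end{introthm}

Let us explain where the exponent $1/2$ comes from, and which ingredients are borrowed. Following Naor \cite{Naor26}, we embed a snowflake of the target into Hilbert space, extend there, and return to the target by a pointwise map. Corollary \ref{cor:hilbert} and Lemma \ref{lem:psi} are versions of his lemmas, and the positive part of Theorem \ref{D} is his argument carried out for $p<1$. That argument requires a Lipschitz extension into Hilbert space, which is not available for a general $\cM$.

Minty's theorem is always available. For two points at distance $\delta$ from each other and at distance $r\gg\delta$ from $\cN$, it gives a relative change of order $(\delta/r)^{1/2}$. If we round the values to a grid with a random threshold, this small change becomes a change of full size $r$ on a set of relative measure $(\delta/r)^{1/2}$. Its cost in $d_p$ is $r^p(\delta/r)^{1/2}$, and this is at most $\delta^p$ exactly when $p\le1/2$.

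Random rounding is familiar from \cite{LN}. Albiac and Ansorena \cite{AA} use an additional variable in a similar way, and so extend $Z$-valued maps on spaces of finite Nagata dimension to maps into the larger space $L_p(Z)$. Here we may not enlarge the target, and the values of $f$ may generate the whole $\sigma$-algebra, so that no independent variable exists. The main new step, Proposition \ref{prop:fresh}, produces the randomness inside the given probability space, in a way that varies with the point of $\cM$ in a Lipschitz manner.

The paper is organized as follows. Section \ref{sec:gluing} contains a gluing lemma. Section \ref{sec:line} constructs a random retraction onto a snowflaked line. The upper bound of Theorem \ref{B} is proved in Section \ref{sec:main}. Section \ref{sec:converse} gives the lower bound and deduces Theorems \ref{A} and \ref{C}. Section \ref{sec:lp} treats $\ell_p$, and Section \ref{sec:open} lists open problems.

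\section{Gluing Extensions Across Scales}\label{sec:gluing}

We may assume that $\cM$ has at least two points, so that all extension constants are at least $1$. Since our targets are complete, we may also assume that $\cN$ is closed. For $x\in\cM$ and $j\in\Z$, we write
\[
r(x)=\rho(x,\cN),\qquad A_j=\{x\in\cM:2^{j-2}\le r(x)\le2^{j+2}\}.
\]
We fix points $a_x\in\cN$ with $\rho(x,a_x)\le2r(x)$, and maximal $2^j$-separated sets $\cN_j\subseteq\cN$. Pairs of points that are far apart will always be compared through $\cN$, using that for any $c>0$,
\begin{equation}\label{eq:far}
\rho(x,y)\ge c\,r(x)\quad\Longrightarrow\quad\rho(x,a_x)+\rho(y,a_x)\le(1+4/c)\rho(x,y).
\end{equation}

\begin{lemma}\label{lem:glue}
Let $0<\beta\le\theta\le1$ and $K\ge1$, and let $g:\cN\to\ell_2$ satisfy $\|g(a)-g(b)\|\le\rho(a,b)^\beta$. Suppose that there are maps $h_j:A_j\to\ell_2$, $j\in\Z$, such that for all $x,y\in A_j$ and $a\in\cN$,
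\begin{enumerate}[label=(\roman*)]
\item $\|h_j(x)-g(a)\|\le K2^{j\beta}$ whenever $\rho(x,a)\le2^{j+4}$,
\item $\|h_j(x)-h_j(y)\|\le K2^{j\beta}(\rho(x,y)/2^j)^\theta$ whenever $\rho(x,y)\le2^j$.
\end{enumerate}
Then $g$ has an extension $h:\cM\to\ell_2$ with
\begin{align}
\|h(x)-g(a)\|&\lesssim K\rho(x,a)^\beta&&\text{for }x\in\cM,\ a\in\cN,\label{eq:h1}\\
\|h(x)-h(y)\|&\lesssim Kr(x)^\beta\Big(\frac{\rho(x,y)}{r(x)}\Big)^\theta&&\text{for }0<\rho(x,y)\le r(x)/2.\label{eq:h2}
\end{align}
In particular, $h$ is $\beta$-H\"older with constant $\lesssim K$.
\end{lemma}

\begin{proof}
For $x\notin\cN$, put $\lambda_j(x)=\max\{0,1-|\log_2r(x)-j|\}$ and $h(x)=\sum_j\lambda_j(x)h_j(x)$. The weights sum to $1$, and $\lambda_j(x)>0$ implies $r(x)/2<2^j<2r(x)$. By (i), we get $\|h(x)-g(a_x)\|\le2Kr(x)^\beta$. Since $r(x)\le\rho(x,a)$ and $\rho(a_x,a)\le3\rho(x,a)$, this gives \eqref{eq:h1}.

Now let $r=r(x)$ and $0<\delta=\rho(x,y)\le r/2$. If $\lambda_j(x)>0$ or $\lambda_j(y)>0$, then $y\in A_j$, $r/4<2^j<3r$, and $\rho(y,a_x)\le5r/2\le2^{j+4}$. We write
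\begin{align*}
h(x)-h(y)={}&\sum_j\lambda_j(x)\big(h_j(x)-h_j(y)\big)\\
&+\sum_j\big(\lambda_j(x)-\lambda_j(y)\big)\big(h_j(y)-g(a_x)\big).
\end{align*}
The first sum is estimated by (ii). The second is estimated by (i) and
\[
\sum_j|\lambda_j(x)-\lambda_j(y)|\le2|\log_2r(x)-\log_2r(y)|\lesssim\delta/r\le(\delta/r)^\theta.
\]
This proves \eqref{eq:h2}. The last assertion follows from \eqref{eq:far}, \eqref{eq:h1} and \eqref{eq:h2}, because $\beta\le\theta$.
\end{proof}

\begin{cor}[cf.\ \cite{Naor01,Naor26}]\label{cor:hilbert}
Let $K=\ee(\cM,\ell_2)<\infty$ and $0<\beta\le1$. Every $g:\cN\to\ell_2$ with $\|g(a)-g(b)\|\le\rho(a,b)^\beta$ has an extension satisfying \eqref{eq:h1} and \eqref{eq:h2} with $\theta=1$. In particular, $\ee(\cM^\beta,\ell_2)\lesssim\ee(\cM,\ell_2)$.
\end{cor}

\begin{proof}
The restriction of $g$ to $\cN_j$ is $2^{j(\beta-1)}$-Lipschitz. We extend it to a $2K2^{j(\beta-1)}$-Lipschitz map $h_j$ on $\cM$. If $a\in\cN$ and $\rho(x,a)\le2^{j+4}$, choose $b\in\cN_j$ with $\rho(a,b)\le2^j$. Then
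\[
\|h_j(x)-g(a)\|\le\|h_j(x)-h_j(b)\|+\|g(b)-g(a)\|\le35K2^{j\beta}.
\]
Hence Lemma \ref{lem:glue} applies with $35K$ in place of $K$.
\end{proof}

\section{Retractions Onto a Snowflaked Line}\label{sec:line}

Fix $0<p\le1$ and put $\kappa=2/p\ge2$. By Theorem \ref{thm:classical}(iv), there is a map $\varphi:\R\to\ell_2$ with $\varphi(0)=0$ and
\begin{equation}\label{eq:phi}
\|\varphi(s)-\varphi(t)\|^2=|s-t|^p,\qquad s,t\in\R.
\end{equation}
For $u\in\ell_2$, we define
\[
D(u)=\inf_{t\in\R}\|u-\varphi(t)\|,\qquad\psi(u)=\inf_{t\in\R}\Big(t+\big(2\|u-\varphi(t)\|\big)^\kappa\Big).
\]
The function $D$ is $1$-Lipschitz. The function $\psi$ is upper semicontinuous, and hence Borel.

\begin{lemma}[cf.\ \cite{Naor26}]\label{lem:psi}
Let $u,u'\in\ell_2$, and write $D=D(u)$ and $\Delta=\|u-u'\|$.
\begin{enumerate}[label=(\alph*)]
\item For every $t\in\R$, we have $|\psi(u)-t|^p\le4\|u-\varphi(t)\|^2$.
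\item If $D>0$ and $\Delta\le D/4$, then $|\psi(u)-\psi(u')|\le2\kappa\Delta(11D)^{\kappa-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $b_t=\|u-\varphi(t)\|$. By \eqref{eq:phi},
\[
|s-t|\le(b_s+b_t)^\kappa\le(2b_s)^\kappa+(2b_t)^\kappa.
\]
Therefore $t-(2b_t)^\kappa\le\psi(u)\le t+(2b_t)^\kappa$, which is (a).

For (b), choose $s$ with $b_s\le4D/3$. If $b_t>4D$, then $b_t>3b_s$. As $(2/3)^\kappa<1/2$, it follows that
\[
t+(2b_t)^\kappa\ge s-(4b_t/3)^\kappa+(2b_t)^\kappa\ge s+\tfrac12(2b_t)^\kappa\ge s+(2b_s)^\kappa.
\]
So the infimum defining $\psi(u)$ may be restricted to those $t$ with $b_t\le4D$. By the mean value theorem,
\[
\psi(u')-\psi(u)\le\sup_{0\le b\le4D}\big((2b+2\Delta)^\kappa-(2b)^\kappa\big)\le2\kappa\Delta(8D+2\Delta)^{\kappa-1}.
\]
The same holds with $u$ and $u'$ interchanged. Since $0<D(u')\le5D/4$, we obtain (b).
\end{proof}

Next, we round the values of $\psi$ at random. For $a,s\in\R$, let
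\[
\rd(a,s)=\lfloor a+s\rfloor-\lfloor s\rfloor.
\]
This is an integer with $|\rd(a,s)-a|<1$. By a \emph{Gaussian pair} we mean a centered jointly Gaussian pair $(\xi,\xi')$ in which both variables have variance $1$.

\begin{lemma}\label{lem:round}
If $(\xi,\xi')$ is a Gaussian pair and $\varepsilon=\|\xi-\xi'\|_2$, then
\[
\PP\big(\rd(a,\xi)\ne\rd(a',\xi')\big)\lesssim|a-a'|+\varepsilon,\qquad a,a'\in\R.
\]
\end{lemma}

\begin{proof}
We may assume that $\varepsilon\le1$. The variables $X=(\xi+\xi')/2$ and $Y=(\xi-\xi')/2$ are independent. The variance of $X$ lies in $[3/4,1]$, so the density of $X$ modulo $1$ is bounded by a universal constant. If $\lfloor a+\xi\rfloor\ne\lfloor a'+\xi'\rfloor$, then $a+X+Y$ lies within $|a-a'|+2|Y|$ of an integer. Conditioning on $Y$, we see that this has probability $\lesssim|a-a'|+\varepsilon$. The case $a=a'=0$ handles the event $\lfloor\xi\rfloor\ne\lfloor\xi'\rfloor$.
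\end{proof}

\begin{prop}\label{prop:retract}
There is a Borel map $R:\ell_2\times\R\to\R$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item For all $u\in\ell_2$ and $s,t\in\R$, we have $|R(u,s)-t|^p\lesssim\|u-\varphi(t)\|^2$.
\item If $u,u'\in\ell_2$ and $(\xi,\xi')$ is a Gaussian pair, then
\[
\E|R(u,\xi)-R(u',\xi')|^p\lesssim\Delta^2+D\Delta+\varepsilon D^2,
\]
where $D=D(u)$, $\Delta=\|u-u'\|$ and $\varepsilon=\|\xi-\xi'\|_2$.
\end{enumerate}
\end{prop}

\begin{proof}
If $D(u)=0$, put $R(u,s)=\psi(u)$. Otherwise, put
\[
k=\rd\big(\log_2(44D(u)),s\big),\qquad R(u,s)=2^{\kappa k}\rd\big(2^{-\kappa k}\psi(u),s\big).
\]
Then $22D(u)<2^k<88D(u)$, and so $|R(u,s)-\psi(u)|^p\le(88D(u))^2$. Together with Lemma \ref{lem:psi}(a), this gives (a).

Applying (a) to $u$ and $u'$, and taking the infimum over $t$, we get
\begin{equation}\label{eq:crude}
|R(u,s)-R(u',s')|^p\lesssim(D+\Delta)^2\qquad\text{for all }s,s'\in\R.
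\end{equation}
This proves (b) when $\Delta\ge D/4$.

Suppose that $\Delta<D/4$. The values $R(u,\xi)$ and $R(u',\xi')$ coincide unless one of the following occurs:
\begin{itemize}
\item $\rd(\log_2(44D(u)),\xi)\ne\rd(\log_2(44D(u')),\xi')$;
\item $\rd(2^{-\kappa k}\psi(u),\xi)\ne\rd(2^{-\kappa k}\psi(u'),\xi')$ for one of the at most two integers $k$ with $22D<2^k<88D$.
\end{itemize}
We have $|\log_2D(u)-\log_2D(u')|\lesssim\Delta/D$. For these values of $k$, Lemma \ref{lem:psi}(b) yields
\[
2^{-\kappa k}|\psi(u)-\psi(u')|\le\frac{2\kappa\Delta(11D)^{\kappa-1}}{(22D)^\kappa}\le\frac\Delta D.
\]
By Lemma \ref{lem:round}, the two values thus differ with probability $\lesssim\Delta/D+\varepsilon$. When they differ, \eqref{eq:crude} bounds the $p$-th power of the difference by a multiple of $D^2$. This proves (b).
\end{proof}

\section{Lipschitz Extensions Into $L_p$}\label{sec:main}

We realize $L_p$ over $\Omega=\R^{\mathbb N}$ with the standard Gaussian product measure, which is isomorphic as a measure space to $[0,1]$. Let $\gamma_1,\gamma_2,\dots$ be the coordinates. For $n\ge0$, let $E_n$ be the conditional expectation given $\gamma_1,\dots,\gamma_n$, and for $n\ge1$ let $P_n=E_n-E_{n-1}$. On the separable Hilbert space $\cH=L_2(\Omega;\ell_2)$, the operators $E_0,P_1,P_2,\dots$ are mutually orthogonal projections that sum to the identity.

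Up to an error $s$, each $h\in\cH$ depends on finitely many coordinates, so the later coordinates can serve as a source of randomness. The difficulty is that the number of coordinates needed is unbounded and depends discontinuously on $h$. We resolve this by letting the tail of $h$ supply the coefficients of the new Gaussian variable.

\begin{prop}\label{prop:fresh}
To every $h\in\cH$ and $s>0$ one can assign an element $T(h,s)\in\cH$ with $\|T(h,s)-h\|\le8s$, and a standard Gaussian variable $\xi(h,s)$ in the closed linear span of $(\gamma_n)$, so that the following holds. Whenever
\[
\eta:=\frac{\|h-h'\|+|s-s'|}{s}\le\frac1{10},
\]
we have
\begin{enumerate}[label=(\roman*)]
\item the pair $(\xi(h,s),\xi(h',s'))$ is independent of the pair $(T(h,s),T(h',s'))$,
\item $\|T(h,s)-T(h',s')\|\lesssim\eta s$,
\item $\|\xi(h,s)-\xi(h',s')\|_2\lesssim\eta$.
\end{enumerate}
\end{prop}

\begin{proof}
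Let $\chi(t)=\min\{1,\max\{0,2-t\}\}$. Define
\[
\tau_n=\frac{\|h-E_nh\|}{s}\quad(n\ge0),\qquad b_0=1,\qquad b_n=\min\Big\{1,\frac{\|P_nh\|}{s}\Big\}\quad(n\ge1).
\]
The sequence $(\tau_n)$ decreases to $0$. By orthogonality, for every $\lambda>0$,
\begin{equation}\label{eq:tail}
\sum_{n:\,\tau_n\le\lambda}\|P_{n+1}h\|^2\le\lambda^2s^2,\qquad\sum_{n:\,\tau_n\le\lambda}b_n^2\le1+\lambda^2.
\end{equation}
In the second sum, the first index contributes at most $1$, and the remaining indices are covered by the first inequality.

We set $c_n=\chi(\tau_n)b_n$ for $n\ge0$, and
\[
T(h,s)=h-\sum_{n\ge0}\chi(\tau_n/4)P_{n+1}h,\qquad\xi(h,s)=\frac1{\|c\|_2}\sum_{n\ge0}c_n\gamma_{n+1}.
\]
By \eqref{eq:tail}, we have $\|T(h,s)-h\|\le8s$ and $c\in\ell_2$. Moreover, $\|c\|_2\ge1$. Indeed, let $m$ be the first index with $\tau_m\le1$. If $m=0$, then $c_0=1$. If $m\ge1$, then
\[
\|c\|_2^2\ge\sum_{n\ge m}b_n^2\ge\min\{1,\tau_{m-1}^2\}=1.
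\]

Now let $\eta\le1/10$, and use primes for the quantities associated with $(h',s')$. Since $|s\tau_n-s'\tau_n'|\le\|h-h'\|$ and $s'\ge9s/10$, we get
\begin{equation}\label{eq:tau}
|\tau_n-\tau_n'|\le\tfrac{10}9\,\eta\max\{1,\tau_n\}\le\tfrac19\max\{1,\tau_n\}.
\end{equation}

(i) Let $m$ be the first index with $\tau_m<3$. For $n\ge m$, both $\tau_n$ and $\tau_n'$ are less than $4$. Hence $T(h,s)$ and $T(h',s')$ are functions of $\gamma_1,\dots,\gamma_m$. For $n<m$, both $\tau_n$ and $\tau_n'$ exceed $2$, so $c_n=c_n'=0$. Hence $\xi(h,s)$ and $\xi(h',s')$ are functions of $\gamma_{m+1},\gamma_{m+2},\dots$.

(ii) Write $\chi_n=\chi(\tau_n/4)$ and $\chi_n'=\chi(\tau_n'/4)$. Then
\[
T(h,s)-T(h',s')=\Big(I-\sum_n\chi_n'P_{n+1}\Big)(h-h')-\sum_n(\chi_n-\chi_n')P_{n+1}h.
\]
The first term has norm at most $\|h-h'\|\le\eta s$. By \eqref{eq:tau}, we have $\chi_n=\chi_n'=0$ if $\tau_n\ge9$, and $|\chi_n-\chi_n'|\le3\eta$ otherwise. By \eqref{eq:tail}, the second term has norm at most $27\eta s$.

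(iii) For $\lambda>0$ and $t\ge0$, we have $|\min\{1,\lambda t\}-\min\{1,t\}|\le|\lambda-1|\min\{1,t\}$. Thus $b_0=b_0'$, and for $n\ge1$,
\[
|b_n-b_n'|\le\frac{\|P_n(h-h')\|}{s'}+\Big|\frac s{s'}-1\Big|b_n.
\]
With $m$ as in (i), only indices $n\ge m$ contribute to $c-c'$. For these, \eqref{eq:tau} gives $|c_n-c_n'|\le|b_n-b_n'|+4\eta b_n$. Summing squares and using \eqref{eq:tail} with $\lambda=3$, we obtain $\|c-c'\|_2\lesssim\eta$. Finally, $\|\xi(h,s)-\xi(h',s')\|_2\le2\|c-c'\|_2/\|c\|_2\lesssim\eta$.
\end{proof}

We can now prove the extension theorem.

\begin{thm}\label{thm:upper}
For every metric space $\cM$ and every $0<p\le1$, we have $\ee(\cM,\Lambda_p)\lesssim\ee(\cM,\ell_2)^2$.
\end{thm}

\begin{proof}
Let $K=\ee(\cM,\ell_2)<\infty$, and let $f:\cN\to\Lambda_p$ be Lipschitz. Multiplying $f$ by a scalar, we may assume that it is $1$-Lipschitz. Put $g(a)=\varphi\circ f(a)\in\cH$. By \eqref{eq:phi},
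\[
\|g(a)-g(b)\|^2=d_p(f(a),f(b))\le\rho(a,b).
\]
Let $h:\cM\to\cH$ be the extension given by Corollary \ref{cor:hilbert} with $\beta=1/2$. For $x\notin\cN$, define
\[
s_x=K\sqrt{r(x)},\qquad u_x=T(h(x),s_x),\qquad\xi_x=\xi(h(x),s_x),
\]
and
\[
F(x)(\omega)=R\big(u_x(\omega),\xi_x(\omega)\big),\qquad\omega\in\Omega.
\]
On $\cN$, we put $F=f$.

Let $x\notin\cN$ and $a\in\cN$. By \eqref{eq:h1} and Proposition \ref{prop:fresh},
\begin{equation}\label{eq:ux}
\|u_x-g(a)\|\le8s_x+\|h(x)-g(a)\|\lesssim K\sqrt{\rho(x,a)}.
\end{equation}
Applying Proposition \ref{prop:retract}(a) with $t=f(a)(\omega)$ and integrating, we get
\begin{equation}\label{eq:FN}
d_p(F(x),f(a))\lesssim K^2\rho(x,a).
\end{equation}
In particular, $F(x)\in L_p$. Of course, \eqref{eq:FN} also holds for $x\in\cN$.

Now let $x,y\in\cM$ be distinct, and write $\delta=\rho(x,y)$ and $r=r(x)$. Let $c\in(0,1/2]$ be a small universal constant, to be specified below. If $\delta\ge cr$, then \eqref{eq:far} and \eqref{eq:FN} give $d_p(F(x),F(y))\lesssim K^2\delta$.

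Suppose that $\delta<cr$. Then $y\notin\cN$, and by \eqref{eq:h2},
\[
\eta=\frac{\|h(x)-h(y)\|+|s_x-s_y|}{s_x}\lesssim\frac\delta r.
\]
We choose $c$ so that this forces $\eta\le1/10$. Consider the functions $D=D(u_x(\cdot))$ and $\Delta=\|u_x(\cdot)-u_y(\cdot)\|_{\ell_2}$ on $\Omega$, and the number $\varepsilon=\|\xi_x-\xi_y\|_2$. By \eqref{eq:ux} with $a=a_x$, and by Proposition \ref{prop:fresh},
\[
\|D\|_2\lesssim K\sqrt r,\qquad\|\Delta\|_2\lesssim\frac{K\delta}{\sqrt r},\qquad\varepsilon\lesssim\frac\delta r.
\]
The Gaussian pair $(\xi_x,\xi_y)$ is independent of $(u_x,u_y)$. We may therefore condition on $(u_x,u_y)$ and apply Proposition \ref{prop:retract}(b). Together with the Cauchy--Schwarz inequality, this yields
\[
d_p(F(x),F(y))\lesssim\|\Delta\|_2^2+\|D\|_2\|\Delta\|_2+\varepsilon\|D\|_2^2\lesssim K^2\delta.\qedhere
\]
\end{proof}

\section{The Converse Estimate and Critical Exponents}\label{sec:converse}

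For $v\in\ell_2$, write $G_v=\sum_nv_n\gamma_n$, so that $d_p(G_v,0)\le\|v\|^p$. To pass from extensions into $L_p$ to extensions into $\ell_2$, we need to recover $v$ from a function close to $G_v$. No linear map can do this, since $L_p$ has trivial dual for $p<1$. We use Huber's robust estimator \cite{Hub} instead.

\begin{lemma}\label{lem:huber}
Let $c_0=10^{-4}$, and let $U$ be the set of those $F\in L_p$ with $d_p(F,G_v)\le c_0$ for some $v\in\ell_2$. There is a map $W:U\to\ell_2$ such that, whenever $d_p(F,G_v)\le c_0$ and $d_p(F',G_v)\le c_0$,
\[
\|W(F)-v\|\le1,\qquad\|W(F)-W(F')\|\lesssim_\theta d_p(F,F')^\theta\quad(0<\theta<1).
\]
\end{lemma}

\begin{proof}
Let $[t]=\max\{-1,\min\{1,t\}\}$. For $Y\in L_2(\Omega)$, let $\Pi Y=(\E Y\gamma_n)_n\in\ell_2$. Then $\|\Pi Y\|\le\|Y\|_2$ and $\Pi G_w=w$. We define $V_F(w)=\Pi[G_w-F]$ for $w\in\ell_2$, and we let $B$ be the closed ball of radius $1/20$ around $v$.

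For $w\in B$, Markov's inequality gives
\[
\PP(|G_w-F|\ge1)\le\PP(|G_v-F|\ge\tfrac12)+\PP(|G_{w-v}|\ge\tfrac12)\le2c_0+\tfrac1{100}<\tfrac1{24}.
\]
Hence, for $w,w'\in B$, we have $[G_w-F]-[G_{w'}-F]=aG_{w-w'}$ for a random variable $0\le a\le1$ with $\PP(a\ne1)\le1/12$. Since $\E\gamma_1^4=3$, H\"older's inequality yields
\[
\|w-w'-V_F(w)+V_F(w')\|=\sup_{\|z\|=1}\E\big((1-a)G_{w-w'}G_z\big)\le\tfrac12\|w-w'\|.
\]
Also, $\|V_F(v)\|\le\sqrt{c_0}=1/100$, because $[t]^2\le|t|^p$. Therefore $w\mapsto w-V_F(w)$ is a $1/2$-contraction of $B$ into itself, and $V_F$ has a zero $w\in B$.

This is the only zero of $V_F$ in $\ell_2$. Indeed, if $V_F(w')=0$, then the non-negative variable $([G_w-F]-[G_{w'}-F])G_{w-w'}$ has mean zero. It follows that $G_{w-w'}=0$ almost surely on the event $\{|G_w-F|<1\}$. This event has positive probability, so $w=w'$. We may thus define $W(F)=w$, independently of the choice of $v$.

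Finally, let $w=W(F)$ and $w'=W(F')$, both of which lie in $B$. The contraction estimate gives
\[
\|w-w'\|\le2\|V_F(w')\|=2\|\Pi Y\|,\qquad Y=[G_{w'}-F]-[G_{w'}-F'].
\]
As $|Y|\le\min\{2,|F-F'|\}$, we have $|Y|^{1/\theta}\le2^{1/\theta}|F-F'|^p$. Consequently,
\[
\|\Pi Y\|\le\|Y\|_{1/\theta}\|\gamma_1\|_{1/(1-\theta)}\lesssim_\theta d_p(F,F')^\theta.\qedhere
\]
\end{proof}

\begin{thm}\label{thm:lower}
For every metric space $\cM$, every $0<p\le1$ and every $0<\theta<1$, we have $\ee(\cM^\theta,\ell_2)^p\lesssim_\theta\ee(\cM,\Lambda_p)$.
\end{thm}

\begin{proof}
Let $K=\ee(\cM,\Lambda_p)<\infty$, and let $g:\cN\to\ell_2$ satisfy $\|g(a)-g(b)\|\le\rho(a,b)^\theta$. Then $d_p(G_{g(a)},G_{g(b)})\le\rho(a,b)^{\theta p}$. So $a\mapsto G_{g(a)}$ is $2^{j(\theta p-1)}$-Lipschitz on $\cN_j$, and this restriction has a $2K2^{j(\theta p-1)}$-Lipschitz extension $F_j:\cM\to\Lambda_p$. As in the proof of Corollary \ref{cor:hilbert},
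\[
d_p(F_j(x),G_{g(a)})\le35K2^{j\theta p}\qquad\text{if }a\in\cN\text{ and }\rho(x,a)\le2^{j+4}.
\]

Put $s_j=(35K/c_0)^{1/p}2^{j\theta}$, and $h_j(x)=s_jW(F_j(x)/s_j)$ for $x\in A_j$. By Lemma \ref{lem:huber} with $v=g(a)/s_j$, we have $\|h_j(x)-g(a)\|\le s_j$ whenever $\rho(x,a)\le2^{j+4}$.

If $x,y\in A_j$ and $\rho(x,y)\le2^j$, then both points lie within $2^{j+4}$ of $a_x$. Moreover, $d_p(F_j(x)/s_j,F_j(y)/s_j)\le\rho(x,y)/2^j$. The same lemma then gives
\[
\|h_j(x)-h_j(y)\|\lesssim_\theta s_j\big(\rho(x,y)/2^j\big)^\theta.
\]
By Lemma \ref{lem:glue} with $\beta=\theta$, the map $g$ has a $\theta$-H\"older extension with constant $\lesssim_\theta(35K/c_0)^{1/p}$.
\end{proof}

This completes the proof of Theorem \ref{B}. To identify the critical exponents, we use a known obstruction to H\"older extension (cf.\ \cite{JLS,Naor01,NR}). We include its short proof.

\begin{lemma}\label{lem:cube}
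Let $0<q<2$ and $\beta>q/2$. There is no $C<\infty$ such that every map from a subset of $\ell_q$ into $\ell_2$ that is $\beta$-H\"older with constant $1$ extends to a map on $\ell_q$ that is $\beta$-H\"older with constant $C$.
\end{lemma}

\begin{proof}
Let $m,n\in\mathbb N$ and $\lambda=m^{\beta/q-1/2}$. For $x\in\{0,1\}^n$, consider the points $y_x=(x,m^{1/q}e_x)$ and $z_x=(x,0)$ of $\ell_q^{n+2^n}$, where $(e_x)$ is the standard basis of $\R^{2^n}$. Put $g(y_x)=\lambda x\in\ell_2^n$. If $x$ and $x'$ are at Hamming distance $k\ge1$, then
\[
\|g(y_x)-g(y_{x'})\|=\lambda\sqrt k\le(k+2m)^{\beta/q}=\|y_x-y_{x'}\|_q^\beta.
\]
Suppose that $h$ extends $g$ with constant $C$. Then $\|h(z_x)-\lambda x\|\le Cm^{\beta/q}$, and $x\mapsto h(z_x)$ changes by at most $C$ along each edge of the cube. By Enflo's inequality \cite{Enf}, a Hilbert-valued map with this last property changes by at most $C\sqrt n$ between some pair of antipodal vertices. Hence
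\[
\lambda\sqrt n\le2Cm^{\beta/q}+C\sqrt n.
\]
Letting $n\to\infty$ gives $C\ge\lambda$, and $\lambda\to\infty$ as $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
If $p\le1/2$, then \eqref{eq:dictionary}, Theorem \ref{thm:upper} and Theorem \ref{thm:classical}(ii) give
\[
\ee(\cM,L_p)^p\lesssim\ee(\cM^p,\ell_2)^2\le1.
\]
If $p>1/2$, choose $\theta<1$ with $\theta p>1/2$. Lemma \ref{lem:cube} with $q=1$, together with Theorem \ref{thm:lower} applied to $(\ell_1,\|\cdot\|_1^p)$, shows that $\ee(\ell_1,L_p)=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Suppose first that $p\le q$. Then $X=(L_q,\|\cdot\|_q^p)$ is a metric space, and $\ee(L_q,L_p)^p=\ee(X,\Lambda_p)$.

Let $p\le\alpha(q)$. We claim that $\ee(X,\ell_2)<\infty$. For $q\le2$, this follows from parts (i) and (iv) of Theorem \ref{thm:classical}. For $2<q<\infty$, it follows from part (iii) and Corollary \ref{cor:hilbert}. For $q=\infty$, it is part (ii). Theorem \ref{thm:upper} now gives $\ee(L_q,L_p)<\infty$.

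Let $p>\alpha(q)$, so that $q<2$ or $q=\infty$, and choose $\theta<1$ with $\theta p>\alpha(q)$. Since $L_q$ contains $\ell_q$ and $L_\infty$ contains $\ell_1$ isometrically, Lemma \ref{lem:cube} gives $\ee(X^\theta,\ell_2)=\infty$. Theorem \ref{thm:lower} now gives $\ee(L_q,L_p)=\infty$.

Finally, suppose that $p>q$. Any $u,v\in L_q$ are joined by a chain of $n$ steps of length $n^{-1/q}\|u-v\|_q$, obtained by changing $u$ to $v$ on successive intervals. As $n^{1-p/q}\to0$, every Lipschitz map $L_q\to L_p$ is constant. Hence $\ee(L_q,L_p)=\infty$.
\end{proof}

\section{Lipschitz Extensions Into $\ell_p$}\label{sec:lp}

Over an atomic measure there is no room for random rounding. The deterministic map $\psi$ can still be used, exactly as in \cite{Naor26}.

\begin{prop}\label{prop:lp}
For every metric space $\cM$ and every $0<p\le1$, we have $\ee(\cM,\ell_p)^p\lesssim\ee(\cM,\ell_2)^2$.
\end{prop}

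\begin{proof}
We first note that, in the notation of Lemma \ref{lem:psi},
\begin{equation}\label{eq:psi}
|\psi(u)-\psi(u')|^p\lesssim(D+\Delta)^{2-p}\Delta^p.
\end{equation}
For $\Delta<D/4$, this is part (b) of that lemma, because $(2\kappa)^p\lesssim1$. Otherwise, it follows from part (a).

Let $K=\ee(\cM,\ell_2)<\infty$, and let $f:\cN\to\ell_p$ be $1$-Lipschitz. Applying $\varphi$ coordinatewise gives a map $g:\cN\to\ell_2(\ell_2)$ with $\|g(a)-g(b)\|\le\rho(a,b)^{p/2}$. Let $h$ be the extension given by Corollary \ref{cor:hilbert} with $\beta=p/2$, and define $F(x)$ by applying $\psi$ coordinatewise to $h(x)$. By Lemma \ref{lem:psi}(a) and \eqref{eq:h1}, the map $F$ extends $f$, and
\[
\|F(x)-f(a)\|_p^p\lesssim K^2\rho(x,a)^p,\qquad x\in\cM,\ a\in\cN.
\]
By \eqref{eq:far}, it remains to consider $0<\delta=\rho(x,y)\le r/2$, where $r=r(x)$. Summing \eqref{eq:psi} over the coordinates and using H\"older's inequality with \eqref{eq:h1} and \eqref{eq:h2}, we get
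\[
\|F(x)-F(y)\|_p^p\lesssim\big(Kr^{p/2}\big)^{2-p}\big(Kr^{p/2-1}\delta\big)^p=K^2\delta^p.\qedhere
\]
\end{proof}

For the negative part of Theorem \ref{D}, the usual linearization by averaging derivatives \cite{Lin} is not enough, since the unit ball of $\ell_p$ is not convex. We average their determinants instead.

\begin{prop}\label{prop:lpneg}
For $0<p\le1$ and $k\in\mathbb N$, we have $\ee(\ell_\infty,\ell_p)\gtrsim_p\sqrt k$.
\end{prop}

\begin{proof}
Let $u_1,\dots,u_N$ be a $1/2$-net in the Euclidean unit sphere of $\R^k$. Define $J:\R^k\to\ell_\infty^N$ by $Jx=(\langle u_i,x\rangle)_i$, so that $\|Jx\|_\infty\ge\|x\|_2/2$. The map $Jx\mapsto x\in\ell_p^k$ is $2k^{1/p-1/2}$-Lipschitz. Suppose that it has a $Kk^{1/p-1/2}$-Lipschitz extension from $\ell_\infty^N$ into $\ell_p$. Composing with the coordinate projection, we obtain such an extension $F:\ell_\infty^N\to\ell_p^k$. It suffices to show that $K\gtrsim_p\sqrt k$.

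By Rademacher's theorem, $F$ is differentiable almost everywhere. Let $S$ be its derivative at some point, and put $v_i=Se_i$. The zonotope $S([-1,1]^N)$ is contained in $Kk^{1/p-1/2}B_{\ell_p^k}$, and
\[
\vol B_{\ell_p^k}=\frac{(2\Gamma(1+1/p))^k}{\Gamma(1+k/p)}\le\big(C_pk^{-1/p}\big)^k.
\]
By the Cauchy--Binet formula, the bound $|\det(u_i)_{i\in I}|\le1$, and the formula for the volume of a zonotope,
\begin{equation}\label{eq:det}
|\det SJ|\le\sum_{|I|=k}|\det(v_i)_{i\in I}|=2^{-k}\vol S([-1,1]^N)\le\big(C_pK/\sqrt k\big)^k.
\end{equation}

By Fubini's theorem, there is $z\in\ell_\infty^N$ such that $F$ is differentiable at $z+Jx$ for almost every $x\in\R^k$. The map $g(x)=F(z+Jx)$ is Lipschitz and satisfies $\|g(x)-x\|_2\le b$ for some constant $b$. By Brouwer's theorem, the image under $g$ of the centered Euclidean ball of radius $t>b$ contains the centered ball of radius $t-b$. The area formula and \eqref{eq:det} give
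\[
(t-b)^k\le\big(C_pK/\sqrt k\big)^kt^k.
\]
Letting $t\to\infty$, we conclude that $K\ge\sqrt k/C_p$.
\end{proof}

\section{Open Problems}\label{sec:open}

Our results concern the targets $L_p$ and $\ell_p$. They do not determine the extension constant from $n$-point sets into arbitrary Banach or $p$-Banach spaces, for which see \cite{Bima,LN,NR}. Two questions arise directly from the proofs.

The loss in the exponent in Theorem \ref{thm:lower} comes from the last step of Lemma \ref{lem:huber}, where we use that Gaussian variables have all moments although they are unbounded.

\begin{question}
Does $\ee(\cM,\Lambda_p)<\infty$ imply $\ee(\cM,\ell_2)<\infty$? In other words, does Theorem \ref{B} hold qualitatively with $\theta=1$?
\end{question}

The volume estimate in Proposition \ref{prop:lpneg} relies on the unit ball of the domain being a cube. It says nothing about $L_q$ with $q<2$.

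\begin{question}
Is $\ee(L_1,\ell_p)$ finite for some $0<p\le1/2$?
\end{question}

\end{document}
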